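\documentclass[a4paper,10pt,reqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HP}{\mathbb{H}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}

\title{The Homotopy Type of Quaternionic Zoll Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Bott and Samelson proved that a Zoll manifold has the cohomology ring of a compact rank one symmetric space. When that space is $\HP^m$, it has remained open whether the manifold must have its homotopy type. In this paper we prove that it does for a set of $m$ of positive lower density, which includes $5$, $7$ and $11$. For every $m$ we prove that the complement of a point has the homotopy type of $\HP^{m-1}$, and that the manifold is $p$-locally equivalent to $\HP^m$ unless $p(p-1)$ divides $2m$. The proof combines the rotation action on the free loop space with a count of holomorphic discs.
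\end{abstract}

\section{Introduction}

In 1954 Bott \cite{Bott} began the topological study of Riemannian manifolds whose geodesics are simple closed curves of one common length. These are called \emph{Zoll manifolds}, or \emph{SC-manifolds}, and the basic examples are the compact rank one symmetric spaces. Bott's work, completed by Samelson \cite{Samelson}, shows that every Zoll manifold has the integral cohomology ring of one of these spaces, called its \emph{model}. Besse asked whether it must be diffeomorphic to its model \cite[Question 7.72]{Besse}.

For the models $S^n$, $\RP^n$ and $\CP^m$ the Bott--Samelson theorem also determines the homotopy type. For $\HP^m$ and the Cayley plane even the homotopy version of Besse's question has remained open; see \cite[\S3]{COS} for a recent account. The cohomology ring does not record enough: it is unchanged if one alters the attaching map of the top cell of $\HP^m$ by any element of $\pi_{4m-2}(S^3)$. More is known for the smaller class of Blaschke manifolds \cite{Sato,KramerStolz}. There one can use a fibration of the tangent sphere over the cut locus by great spheres, which a Zoll metric does not provide.

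Our aim is to study the homotopy question for the model $\HP^m$. Let us call a prime $p$ \emph{exceptional} if $p(p-1)$ divides $2m$. The prime $2$ is always exceptional.

\begin{theorem}\label{MainTheorem}
Let $M$ be a Zoll manifold with model $\HP^m$, where $m\geqslant 2$.
\begin{enumerate}
\item The complement of a point in $M$ is homotopy equivalent to $\HP^{m-1}$.
\item If $p$ is not exceptional, then $M$ is $p$-locally equivalent to $\HP^m$.
\item If $m+1$ annihilates the $p$-primary part of $\pi_{4m-2}(S^3)$ for each exceptional prime $p$, then $M$ is homotopy equivalent to $\HP^m$.
\end{enumerate}
\end{theorem}

The $2$-primary torsion of $\pi_\ast(S^3)$ is annihilated by $4$ \cite{James}, and $\pi_{18}(S^3)=\Z_{30}$ \cite{Toda}. We therefore obtain the following.

\begin{corollary}\label{MainCorollary}
Suppose that $m=5$, or that $m\equiv 3\pmod 4$ and no odd prime is exceptional. Then every Zoll manifold with model $\HP^m$ is homotopy equivalent to $\HP^m$.
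\end{corollary}

The corollary applies to every prime $m>3$ congruent to $3$ modulo $4$. An odd prime that is exceptional for an odd $m$ is congruent to $3$ modulo $4$, and the sum of $2/(p(p-1))$ over such primes is less than $1/2$. The corollary therefore applies to a set of $m$ of lower density greater than $1/8$.

Theorem~\ref{MainTheorem} is not a complete answer to the homotopy question. For the remaining $m$ it leaves the attaching map of the top cell undetermined at the exceptional primes. We do not treat the Cayley plane, or the homeomorphism type.

The proof uses the following objects. Let $SM$ be the unit tangent bundle, $LM$ the free loop space, and $y$ a generator of $H^4(M;\Z)$.
\begin{enumerate}
\item \emph{The manifold of geodesics.} The geodesic flow is a free circle action on $SM$. We write $C$ for the quotient and $u\in H^2(C;\Z)$ for the Euler class, with either sign.

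\item \emph{The negative bundle.} The prime closed geodesics form a copy of $SM$ in $LM$, which is a critical manifold of index $3$ for the energy. Its negative bundle descends to a vector bundle $N$ of rank $3$ over $C$. We write $B\to C$ for the sphere bundle of $N$ and $e\in H^2(B;\Z)$ for the Euler class of its vertical tangent bundle.

\item \emph{The attaching map.} Morse theory attaches the negative disc bundle to the constant loops. This can be done equivariantly for the rotation of loops, so the attaching map descends to a map $f\colon B\to M$.
\end{enumerate}
Put $h(z_1,z_2)=\sum_{i=0}^m z_1^iz_2^{m-i}$.

\begin{proposition}\label{KeyProposition}
The generator $y$ and the orientation of $N$ can be chosen so that the classes $x_1=(u+e)/2$ and $x_2=(u-e)/2$ in $H^2(B;\Q)$ satisfy
\[f^\ast y=x_1^2,\qquad h(x_1^2,x_2^2)=0.\]
\end{proposition}

The proposition allows us to write $C$ as the quotient of a $(4m-2)$-connected manifold by a free action of $U(2)$. The subgroup $SU(2)$ gives one map from $\HP^{m-1}$ to $M$, and circle subgroups, together with reversal of geodesics, give further such maps at odd primes. Theorem~\ref{MainTheorem} follows by comparing the obstructions to extending these maps over $\HP^m$.

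To prove the proposition we use rotation of loops and the homology suspension to determine the cohomology ring of the symplectic cut of $T^\ast M$ up to two parameters. Associativity of the quantum product removes one parameter, and integrality removes the other. Several ingredients have precedents. Loop spaces were used to study manifolds of geodesics by Reznikov \cite{Reznikov} and by Radeschi and Wilking \cite{RadeschiWilking}, and the symplectic cut was studied by Audin \cite{Audin}. Our count of discs adapts the length estimate and regularity argument of Cieliebak and Latschev \cite{CieliebakLatschev}.

Here is the plan of the paper. Section~\ref{SuspensionSection} collects what we need from Morse theory. In section~\ref{TheoremSection} we deduce Theorem~\ref{MainTheorem} from Proposition~\ref{KeyProposition}. In section~\ref{PropositionSection} we prove Proposition~\ref{KeyProposition}, using a count of holomorphic discs that is carried out in section~\ref{DiscSection}.

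\section{Geodesics and the homology suspension}\label{SuspensionSection}

From now on $M$ is as in Theorem~\ref{MainTheorem}, $n=4m$ is its dimension, and its prime geodesics have length $1$. By the Bott--Samelson theorem \cite[Theorem 7.23]{Besse}, $M$ is simply connected, and every unit speed geodesic has three conjugate instants in $(0,1)$, counted with multiplicity. In particular $M$ is $3$-connected. All normal Jacobi fields are periodic, so each positive integer is a conjugate instant of multiplicity $n-1$.

Fix points $o,o'\in M$ at a small distance $\varepsilon>0$. Let $\Omega$ be the space of paths from $o$ to $o'$, and $\Omega^{<\lambda}$ the subspace where the energy is less than $\lambda^2$.

\begin{lemma}\label{PathLemma}
The geodesics from $o$ to $o'$ are nondegenerate. Exactly two have length less than $1$; they have lengths $\varepsilon$, $1-\varepsilon$ and indices $0$, $3$. The inclusion $S^3\simeq\Omega^{<1}\to\Omega$ is $(n+1)$-connected. The homology suspension $H_3(\Omega)\to H_4(M)$ is an isomorphism, and $\pi_{n-1}(M)\cong\pi_{n-2}(S^3)$.
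\end{lemma}

\begin{proof}
Let $\delta$ be the injectivity radius. Since geodesics are simple, the compact set $\exp_o\{\delta\leqslant|v|\leqslant 1-\delta\}$ misses $o$, and so misses $o'$ if $\varepsilon$ is small. Thus all geodesics from $o$ to $o'$ lie on one closed geodesic and have lengths $k\pm\varepsilon$ with $k\in\Z$. By periodicity of Jacobi fields, the only conjugate instant at distance less than $\delta$ from an integer is that integer. This gives the first two claims, and shows that the longer geodesics have index at least $n+2$. The rest follows from Morse theory \cite{Milnor} and the Hurewicz theorem.
\end{proof}

The group $O(2)$ acts on $LM$ by rotating and reversing loops. Let $DN$ and $\tilde B$ be the disc and sphere bundles of the negative bundle over $SM$, so that $\tilde B=SM\times_CB$ and $B=\tilde B/S^1$.

\begin{lemma}\label{LoopLemma}
There is an $O(2)$-equivariant map $\Phi\colon DN\to LM$ that restricts to the inclusion of the prime geodesics on the zero section and sends $\tilde B$ into the constant loops. For each fibre $D^3$ of $DN$ the map
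\[S^4=(D^3\times S^1)/{\sim}\ \longrightarrow M,\qquad (w,t)\mapsto\Phi(w)(t),\]
represents a generator of $H_4(M;\Z)$. Here $\sim$ collapses each circle $\{w\}\times S^1$ with $w\in\partial D^3$.
\end{lemma}

\begin{proof}
The nonconstant critical points of the energy form one copy of $SM$ for each length $k\geqslant1$. The null space of the Hessian consists of the periodic Jacobi fields, and has dimension $2n-1$, so the energy is Morse--Bott. Every periodic normal field is the sum of a Jacobi field and a field vanishing at time $0$. The index therefore equals the index with fixed endpoints, which is $3$ for $k=1$ and at least $n+2$ otherwise.

Map $DN$ into $LM$ by a rescaled exponential map. The image of $\tilde B$ lies below the first positive critical level, and this sublevel set deforms equivariantly onto the constant loops \cite{Klingenberg}. Appending the deformation along a collar of $\tilde B$ gives $\Phi$. By Morse theory each fibre generates $H_3(LM,M)\cong\pi_3(LM,M)$.

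The displayed construction assigns a class in $H_4(M)$ to every element of $\pi_3(LM,M)$. Since the constant loops are a section of the evaluation fibration, $\pi_3(\Omega M)\to\pi_3(LM,M)$ is an isomorphism. On $\pi_3(\Omega M)\cong H_3(\Omega M)$ the construction is the homology suspension, which is an isomorphism by Lemma~\ref{PathLemma}.
\end{proof}

We define $f\colon B\to M$ to be the map induced by $\Phi|_{\tilde B}$. The formula
\begin{equation}\label{Homotopy}
\tilde B\times[0,1]\to M,\qquad(w,s)\mapsto\Phi(sw)(0)
\end{equation}
gives a homotopy from $\tilde B\to SM\to M$ to $\tilde B\to B\xrightarrow{f}M$.

\begin{lemma}\label{GysinLemma}
The even cohomology of $SM$ is $\Z[y]/(y^{m+1},(m+1)y^m)$, and its odd cohomology vanishes in degrees less than $n+3$. The manifold $C$ is simply connected, $H^3(C;\Z)=0$, and $y$ lifts to a class $a\in H^4(C;\Z)$. The map $\Z[u,a]\to H^{\mathrm{even}}(C;\Z)$ is surjective, and is injective in degrees less than $n$.
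\end{lemma}

\begin{proof}
The first claim follows from the Gysin sequence of $SM\to M$, since $\chi(M)=m+1$. The space $SM$ is $3$-connected, so $C$ is simply connected. The other claims follow by induction on the degree from the Gysin sequence of $SM\to C$.
\end{proof}

\section{Proof of Theorem~\ref{MainTheorem}}\label{TheoremSection}

In this section we assume Proposition~\ref{KeyProposition}. We write $\eta\colon S^{n-1}\to\HP^{m-1}$ for the Hopf map, and $\iota\in H^4(\HP^\infty;\Z)$ for the generator that pulls back to the square of a generator of $H^2(\CP^\infty;\Z)$.

\subsection{A principal $U(2)$-bundle.}

\begin{lemma}\label{BundleLemma}
There is a principal $U(2)$-bundle $P\to C$ with $P/SU(2)=SM$ and $P/T^2=B$, such that the torus bundle $P\to B$ has Chern classes $x_1,x_2$. The manifold $P$ is $(n-2)$-connected, and $\pi_{n-1}(P)$ is infinite cyclic. It has a generator $g$ such that any map $S^{n-1}\to P$ that is equivariant along $S^1\to T^2$, $z\mapsto(z^c,z^d)$, represents $h(c^2,d^2)g$.
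\end{lemma}

\begin{proof}
Suppose that $w_2(N)=0$. Then $e/2$ is integral, so $H^4(C;\Z)$ is a summand of the free group $H^4(B;\Z)$. The equation $f^\ast y=u^2/4+u(e/2)+(e/2)^2$ shows that $u^2$ is divisible by $4$, which contradicts Lemma~\ref{GysinLemma}. Thus $w_2(N)$ is the reduction of $u$, and $N$ is the adjoint bundle of a Hermitian $2$-plane bundle $E$ with $c_1(E)=u$. Let $P$ be its frame bundle. Then $P/SU(2)=SM$, $P/T^2=B$, and the Chern roots are $x_1,x_2$.

On $\tilde B$ we have $u=0$, and so $c_2(E)=-x_1^2=-y$ by \eqref{Homotopy}. Since $H^4(SM)$ injects into $H^4(\tilde B)$, the $S^3$-bundle $P\to SM$ has Euler class $-y$. Its Gysin sequence and Lemma~\ref{GysinLemma} show that the only reduced cohomology of $P$ in degrees up to $n$ is $H^{n-1}(P)=\Z$. As $P$ is simply connected, the claims about its homotopy groups follow.

Let $\omega\in H^n(BU(2);\Z)$ be the primary obstruction to a section of the Borel fibration $P\to C\to BU(2)$. For each connected closed subgroup $G$, the restriction of $\omega$ generates the kernel of $H^n(BG)\to H^n(P/G)$. Taking $G=T^2$, Proposition~\ref{KeyProposition} shows that $\omega$ is a rational multiple of $h(x_1^2,x_2^2)$. Taking $G=SU(2)$, we see that $\omega$ restricts to $\pm(m+1)\iota^m$. The multiple is therefore $\pm1$.

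An equivariant map $S^{n-1}\to P$ is a section over $\CP^{2m-1}$ of the fibration pulled back to $BS^1$. Up to a universal sign, its homotopy class is the obstruction to extending the section over $\CP^{2m}$. The last claim follows by naturality.
\end{proof}

Let $F$ be the composite $P\to B\xrightarrow{f}M$, and put
\[\theta=F_\ast g\in\pi_{n-1}(M)\cong\pi_{n-2}(S^3).\]
This group is finite. The map $F$ is $T^2$-invariant, and by \eqref{Homotopy} it is homotopic to the $SU(2)$-invariant map $P\to SM\to M$.

\subsection{Maps from $\HP^{m-1}$ to $M$.}

\begin{lemma}\label{FirstMapLemma}
There is a map $k\colon\HP^{m-1}\to M$ with $k^\ast y=\iota$ and $k_\ast\eta=(m+1)\theta$.
\end{lemma}

\begin{proof}
Since $P$ is $(n-2)$-connected there is an $SU(2)$-equivariant map $S^{n-1}\to P$. It induces $k\colon\HP^{m-1}\to SM\to M$, and $k^\ast y=\iota$ because $c_2(E)=-y$ on $SM$. The map is equivariant along $z\mapsto(z,z^{-1})$, and so represents $h(1,1)g=(m+1)g$.
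\end{proof}

We may deform $k$ into the complement of a point. It then induces an isomorphism on cohomology between simply connected spaces, and this proves part~1 of Theorem~\ref{MainTheorem}.

For a prime $p$ let $M_{(p)}$ be the localization of $M$, and put
\[\cO_p=\{k_\ast\eta\mid k\colon\HP^{m-1}\to M_{(p)},\ k^\ast y=\iota\}\subset\pi_{n-1}(M)_{(p)}.\]
We have just seen that $(m+1)\theta\in\cO_p$.

\begin{lemma}\label{SecondMapLemma}
Let $p$ be odd. For every residue $\bar d$ modulo $p$ there is $\rho\in\Z_{(p)}$ with $\rho\equiv h(1,\bar d^{\,2})\pmod p$ and $\rho\theta\in\cO_p$.
\end{lemma}

\begin{proof}
Reversal of loops induces an involution $\tau$ of $B$ with $f\tau=f$, $\tau^\ast u=-u$ and $\tau^\ast e=\pm e$. Since $f^\ast y=(u+e)^2/4$ is invariant, we have $\tau^\ast e=-e$. Thus $\tau^\ast x_i=-x_i$, and $\tau$ is covered by an antilinear isometry of the line bundle with Chern class $x_i$. Its square is multiplication by a function $\lambda\colon B\to S^1$ with $\lambda\tau=\bar\lambda$. As $B$ is simply connected, $\lambda=\pm\exp(\sqrt{-1}\,\psi)$ for a real function $\psi$ with $\psi\tau=-\psi$. After multiplying the isometry by $\exp(-\sqrt{-1}\,\psi/2)$, its square is $\pm1$.

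In this way we obtain a lift $\tilde\tau$ of $\tau$ to $P$ that conjugates each element of $T^2$ to its inverse, and whose square lies in $\{\pm1\}^2\subset T^2$. Choose positive integers $c\equiv1$ and $d\equiv\bar d$ modulo $p$ with $\tilde\tau^2=((-1)^c,(-1)^d)$. Then $z\mapsto(z^c,z^d)$ and $j\mapsto\tilde\tau$ define an action on $P$ of the group $\Pin(2)=S^1\cup jS^1\subset SU(2)$, and $F$ is invariant under this action.

The group $\Pin(2)$ acts freely on $S^{n-1}$ with quotient of dimension $n-2$, so there is an equivariant map $S^{n-1}\to P$. Composing it with $F$ gives a map $S^{n-1}/\Pin(2)\to M$. The projection $S^{n-1}/\Pin(2)\to\HP^{m-1}$ has fibre $\RP^2$, and so is an isomorphism on cohomology with coefficients in any $\Z_{(p)}$-module. By obstruction theory, the map to $M_{(p)}$ factors up to homotopy through some $k\colon\HP^{m-1}\to M_{(p)}$. By Proposition~\ref{KeyProposition} and Lemma~\ref{BundleLemma},
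\[k^\ast y=c^2\iota,\qquad k_\ast\eta=h(c^2,d^2)\theta.\]

Since $c$ is prime to $p$, there is a self-equivalence of $\HP^\infty_{(p)}$ that multiplies $\iota$ by $c^2$ \cite{Sullivan}. A cellular representative has degree $c^{2m}$ on the $n$-cell, so its restriction to $\HP^{m-1}_{(p)}$ sends $\eta$ to $c^{2m}\eta$. Composing $k$ with the inverse of this restriction proves the lemma, with $\rho=c^{-2m}h(c^2,d^2)$.
\end{proof}

\begin{lemma}\label{CosetLemma}
If $\theta_1,\theta_2\in\cO_p$, then $\theta_1+s(\theta_2-\theta_1)\in\cO_p$ for every integer $s\geqslant0$.
\end{lemma}

\begin{proof}
In this proof all spaces are localized at $p$. Let $k_1,k_2$ realize $\theta_1,\theta_2$. The map $k_1$ is $(n-1)$-connected, so $k_2\simeq k_1\phi$ for a self-map $\phi$ of $\HP^{m-1}$ with $\phi^\ast\iota=\iota$. The Hopf fibration gives
\[\pi_{n-1}(\HP^{m-1})=\Z_{(p)}\eta\oplus\pi_{n-2}(S^3),\]
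where the second summand is included by suspension followed by $S^4\subset\HP^{m-1}$. The map $\phi$ fixes this summand, because its restriction to $S^4$ is homotopic to the inclusion. It also fixes $\eta$ modulo torsion: in the minimal model, the generator dual to $\eta$ has differential $\iota^m$. Thus $\phi_\ast\eta=\eta+\delta$ with $\phi_\ast\delta=\delta$ and $k_{1\ast}\delta=\theta_2-\theta_1$. The map $k_1\phi^s$ realizes the required element.
\end{proof}

\subsection{Conclusion of the proof.}

Suppose that $p$ is not exceptional. We claim that $h(1,\bar d^{\,2})\not\equiv m+1\pmod p$ for some $\bar d$. If $p\nmid m$, take $\bar d=0$. If $p\mid m$, then $p-1$ does not divide $2m$, so $p\geqslant5$. For a primitive root $\bar d$ we then have
\[h(1,\bar d^{\,2})-(m+1)\equiv\bar d^{\,2}\,\frac{\bar d^{\,2m}-1}{\bar d^{\,2}-1}\not\equiv0\pmod p.\]
This proves the claim. The $p$-local class $\theta$ has order a power of $p$, so Lemmas~\ref{FirstMapLemma}, \ref{SecondMapLemma} and \ref{CosetLemma} show that $0\in\cO_p$. Hence there is a map $\HP^m\to M_{(p)}$ that pulls $y$ back to $\iota$. It is a $p$-local equivalence, and this proves part~2.

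Under the hypothesis of part~3, Lemma~\ref{FirstMapLemma} shows that $0\in\cO_p$ for the exceptional primes as well. We therefore have a map $\HP^m\to M_{(p)}$ pulling $y$ back to $\iota$ for every prime $p$. These maps have the same rationalization, since the rational homotopy of $M$ lies in degrees $4$ and $n+3$. For a finite complex $K$ and a simply connected space $M$ of finite type, the set $[K,M]$ is the pullback of the sets $[K,M_{(p)}]$ over $[K,M_\Q]$ \cite[\S II.5]{HMR}. We obtain a map $\HP^m\to M$ that pulls $y$ back to $\iota$, and this is a homotopy equivalence.\qed

\section{Proof of Proposition~\ref{KeyProposition}}\label{PropositionSection}

Let $X$ be the symplectic cut \cite{Lerman} obtained from the unit disc bundle of $T^\ast M$ by collapsing the orbits of the geodesic flow on its boundary. It is a closed simply connected symplectic manifold, containing $M$ as a Lagrangian submanifold and $C$ as a symplectic submanifold of codimension $2$. As a space it is the double mapping cylinder of $M\leftarrow SM\to C$.

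\subsection{The cohomology of $X$.}

The Thom isomorphism gives $H^\ast(X,M)\cong H^{\ast-2}(C)$. We write $u\in H^2(X;\Z)$ for the Poincar\'e dual of $C$. This fixes the sign of $u$ on $C$; Proposition~\ref{KeyProposition} for the other sign follows by reversing the orientation of $N$. The group $H_2(X)\cong H_2(X,M)$ is generated by a class $\beta$ with $\langle u,\beta\rangle=1$.

By Lemma~\ref{GysinLemma}, $y$ extends to a class $a\in H^4(X;\Z)$. For even $j$ we then have an exact sequence
\[0\to H^{j-2}(C)\to H^j(X)\to H^j(M)\to0,\]
whose first map multiplies a polynomial in $u$ and $a$ by $u$.

\begin{lemma}\label{CutLemma}
The map $\Z[u,a]\to H^{\mathrm{even}}(X;\Z)$ is surjective, and is injective in degrees up to $n$. In degree $n+4$ its kernel has rank $2$ and contains an element $R=a^{m+1}-uG$ with $G\in\Z[u,a]$.
\end{lemma}

\begin{proof}
All but the rank follow from the exact sequence and Lemma~\ref{GysinLemma}. There are $m+2$ monomials of degree $n+4$. By Poincar\'e duality for $C$, the group $H^{n+4}(X)\cong H^{n+2}(C)$ has the same rank as $H^{n-4}(C)$, which is $m$.
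\end{proof}

For the rest of this section coefficients are rational unless we say otherwise. Let $\tilde X$ be the double mapping cylinder of $M\leftarrow\tilde B\to B$. We have a Thom isomorphism $H^{\ast-2}(B)\cong H^\ast(\tilde X,M)$, written $z\mapsto Uz$. Also
\[H^\ast(B)=H^\ast(C)\oplus eH^\ast(C),\qquad e^2=p_1(N).\]
The antipodal map of $N$ acts on $\tilde X$ and reverses $e$. By the five lemma, $H^\ast(X)$ is the invariant part of $H^\ast(\tilde X)$.

The homotopy \eqref{Homotopy} defines a retraction $\tilde X\to M$ that extends $f$. Let $y_+$ be the pullback of $y$ along it, and let $y_-$ be the image of $y_+$ under the antipodal map. Then $A=(y_++y_-)/2$ lies in $H^4(X)$ and differs from $a$ by a multiple of $u^2$. We may therefore write
\[p_1(N)=4(\ell A+\kappa u^2)\in H^4(C)\]
with $\ell,\kappa\in\Q$. In fact $\ell$ is an integer, because the pullback of $N$ to $SM$ is spin and has rank $3$, so that its first Pontrjagin class is divisible by $4$.

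Put $w=u^2(\ell A+\kappa u^2)$ and define elements of the polynomial ring $\Pi=\Q[u,A]$ by
\[R_0=h(A+\sqrt w,A-\sqrt w),\qquad R_1=uR_0,\qquad R_2=(A+\sqrt w)^{m+1}+(A-\sqrt w)^{m+1}.\]

\begin{lemma}\label{RelationLemma}
For a suitable orientation of $N$ we have $y_+-y_-=Ue$. The class $R_0$ vanishes on $C$, the classes $R_1$ and $R_2$ vanish on $X$, and $\int_XA^mR_0=\pm1$.
\end{lemma}

\begin{proof}
The anti-invariant part of $H^4(\tilde X)$ is spanned by $Ue$. A point of $C$ determines a map $S^4=S^1\ast S^2\to\tilde X$, where $S^1$ is the geodesic and $S^2$ is the fibre of $B$. Lemma~\ref{LoopLemma} says that $y_+$ takes the value $\pm1$ on this sphere. The antipodal map reverses its orientation, so $y_+-y_-$ takes the value $\pm2$. So does $Ue$, and the first claim follows.

It follows that $(y_+-y_-)^2=4w$. Thus $R_2=y_+^{m+1}+y_-^{m+1}=0$ and
\[Ue\cdot R_0=y_+^{m+1}-y_-^{m+1}=0.\]
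Since $M$ has no odd cohomology, the last equation holds in $H^\ast(\tilde X,M)$. Hence $R_0$ vanishes on $C$, and $R_1=0$. Moreover $R_0$ comes from $H^n(X,C)\cong H^0(M)$, so is a multiple of the Poincar\'e dual of $M$. Both classes restrict on $M$ to $\pm(m+1)y^m$. The multiple is therefore $\pm1$, which gives the last claim.
\end{proof}

\subsection{The quantum product.}

We use the following results of Biran and Cornea \cite[Theorem A]{BiranCornea}, written in cohomological notation. Let $M\subset X$ be a closed monotone Lagrangian of dimension $n$ whose minimal Maslov number exceeds $n+1$, and let $q$ be a variable whose degree is that number. Then $H^\ast(M;\Z_2)[q^{\pm1}]$ carries a unital associative product $\ast$ that deforms the cup product by counts of holomorphic discs. There is a unital homomorphism of $\Z_2[q^{\pm1}]$-algebras to this ring from the mod $2$ quantum cohomology of $X$. It agrees with restriction in degrees less than $|q|$.

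\begin{proposition}\label{DiscProposition}
The class $\beta$ has positive area and Maslov index $n+4$. Thus $M\subset X$ is monotone and $c_1(X)=(2m+2)u$. Moreover $y\ast y^m=q$.
\end{proposition}

We will prove this in section~\ref{DiscSection}.

Let $H=H^{\mathrm{even}}(X)$, and write $\langle\cdots\rangle$ for the genus zero Gromov--Witten invariants in the class $\beta$. Define symmetric bilinear maps $\mu,\nu\colon H\times H\to H$ by
\[\int_X\mu(z_1,z_2)z_3=\langle z_1,z_2,z_3\rangle,\qquad\int_X\nu(z_1,z_2)z_3=\langle A,z_1,z_2,z_3\rangle.\]
They lower degrees by $n+4$ and $n+2$ respectively. We need two standard facts \cite[Chapters 7 and 11]{McDuffSalamon}. First, the product
\[z_1z_2+q\,\mu(z_1,z_2)+qs\,\nu(z_1,z_2)\]
on $H[q,s]/(q^2,s^2)$ is unital and associative; it is a truncation of the big quantum product at $sA$. Second, the divisor axiom gives $\nu(u,z)=\mu(A,z)$.

Evaluating $Q\in\Pi$ at $u$ and $A$ using this product gives an element $\bar Q+q\,\sigma(Q)+qs\,\sigma'(Q)$, where $\bar Q$ is the classical value. The linear maps $\sigma,\sigma'\colon\Pi\to H$ vanish on $1$, $u$ and $A$, and
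\begin{equation}\label{Leibniz}
\sigma(Q_1Q_2)=\bar Q_1\sigma(Q_2)+\bar Q_2\sigma(Q_1)+\mu(\bar Q_1,\bar Q_2).
\end{equation}
The same identity holds for $\sigma'$ with $\nu$ in place of $\mu$.

\begin{lemma}\label{NonzeroLemma}
The number $\sigma(R_2)\in H^0(X)=\Q$ is nonzero.
\end{lemma}

\begin{proof}
Let $R=a^{m+1}-uG$ be as in Lemma~\ref{CutLemma}. The relations in degree $n+4$ are spanned by $R_2$ and $uR_1$, and $\sigma(uR_1)=0$ by \eqref{Leibniz}. It is therefore enough to show that $\sigma(R)\neq0$. By \eqref{Leibniz} this number is the integer $\langle a,a^m,\mathrm{pt}\rangle-\langle u,G,\mathrm{pt}\rangle$. In the mod $2$ quantum cohomology of $X$ we have
\[a\ast a^m-u\ast G=\sigma(R)\,q.\]
The homomorphism to $H^\ast(M;\Z_2)[q^{\pm1}]$ sends $u$, $a$, $a^m$ to $0$, $y$, $y^m$. By Proposition~\ref{DiscProposition}, $\sigma(R)$ is odd.
\end{proof}

The next lemma is a first-order instance of the fact that the relations of big quantum cohomology are closed under the Poisson bracket \cite{HMT}. We give a direct proof.

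\begin{lemma}\label{PoissonLemma}
There are $\lambda,\lambda'\in\Q$ such that
\begin{equation}\label{Poisson}
\partial_uR_1+\lambda u\,\partial_AR_1=\tfrac12\lambda'\,\partial_AR_2\quad\text{in }\Pi.
\end{equation}
\end{lemma}

\begin{proof}
Extend $\sigma$, $\sigma'$ and $Q\mapsto\bar Q$ to $H$-linear maps $\Pi\otimes H\to H$. Put $\delta_1=u\otimes1-1\otimes u$ and $\delta_2=A\otimes1-1\otimes A$. For $Q\in\Pi$, equation \eqref{Leibniz} gives
\[\sigma(\delta_2Q)=\mu(A,\bar Q)=\nu(u,\bar Q)=\sigma'(\delta_1Q).\]
By linearity, $\sigma(\delta_2Q)=\sigma'(\delta_1Q)$ for all $Q\in\Pi\otimes H$. Similarly $\sigma(R_iQ)=\sigma(R_i)\bar Q$ and $\sigma'(R_iQ)=\sigma'(R_i)\bar Q$ for $i=1,2$.

Since $\bar R_i=0$, Taylor's formula gives $R_i\otimes1=R_{i1}\delta_1+R_{i2}\delta_2$, where $\bar R_{i1}$ and $\bar R_{i2}$ are the classical values of $\partial_uR_i$ and $\partial_AR_i$. Take $Q=R_{11}R_{22}-R_{12}R_{21}$. Then
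\[\delta_2Q=R_{11}R_2-R_{21}R_1,\qquad\delta_1Q=R_{22}R_1-R_{12}R_2,\]
and so in $H^n(X)$ we have
\[\sigma(R_2)\,\partial_uR_1-\sigma(R_1)\,\partial_uR_2=\sigma'(R_1)\,\partial_AR_2-\sigma'(R_2)\,\partial_AR_1.\]
For degree reasons $\sigma(R_1)=0$, $\sigma'(R_1)\in\Q$ and $\sigma'(R_2)\in\Q u$. We may divide by $\sigma(R_2)$ by Lemma~\ref{NonzeroLemma}, and the resulting identity holds in $\Pi$ by Lemma~\ref{CutLemma}.
\end{proof}

\subsection{Determination of $\kappa$ and $\ell$.}

Write $b_j=\binom{m+1}{j}$. Modulo $u^6$ we have
\begin{align*}
R_0&\equiv b_1A^m+b_3\ell A^{m-1}u^2+(b_3\kappa+b_5\ell^2)A^{m-2}u^4,\\
\tfrac12R_2&\equiv A^{m+1}+b_2\ell A^mu^2+(b_2\kappa+b_4\ell^2)A^{m-1}u^4.
\end{align*}
The coefficient of $A^m$ in \eqref{Poisson} gives $\lambda'=1$. The coefficient of $A^{m-1}u^2$ gives $3b_3\ell+\lambda mb_1=mb_2\ell$, so that $\lambda=\ell/2$. The coefficient of $A^{m-2}u^4$ gives
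\[5(b_3\kappa+b_5\ell^2)+\tfrac12(m-1)b_3\ell^2=(m-1)(b_2\kappa+b_4\ell^2).\]
Using $(m-1)b_2=3b_3$, $(m-2)b_3=4b_4$ and $(m-3)b_4=5b_5$, this becomes $b_3(2\kappa+\ell^2/2)=0$. Since $m\geqslant2$ we conclude that
\[\kappa=-\ell^2/4.\]

If $\ell$ were zero we would have $R_2=2A^{m+1}$ and $A^mR_0=(m+1)A^{2m}$, contradicting Lemma~\ref{RelationLemma}. So we may identify $\C[u,A]$ with the ring of symmetric polynomials in two variables by
\[u=(z_1+z_2)/\sqrt\ell,\qquad A=(z_1^2+z_2^2)/2.\]
Then $4w=(z_1^2-z_2^2)^2$. In terms of Schur polynomials,
\begin{gather*}
R_0=h(z_1^2,z_2^2)=\sum_{j=0}^m(-1)^js_{(2m-j,j)},\\
\sqrt\ell\,R_1=s_{(2m+1)},\qquad R_2=2s_{(2m+2)}-s_{(1)}s_{(2m+1)}.
\end{gather*}
Thus $\C[u,A]/(R_1,R_2)$ is the cohomology ring of the Grassmannian of $2$-planes in $\C^{2m+2}$. It is one-dimensional in degree $2n$, so integration over $X$ is a multiple of integration over the Grassmannian.

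In this ring $uR_0=0$, and $A\equiv-z_1z_2$ modulo $u$. Hence $A^mR_0=(-1)^ms_{(m,m)}R_0$, whose integral over the Grassmannian is $1$. By Lemma~\ref{RelationLemma} the multiple is $\pm1$. The degree of the Grassmannian is a Catalan number, and we find that
\[\int_Xu^{4m}=\pm\frac1{\ell^{2m}}\cdot\frac1{2m+1}\binom{4m}{2m}.\]
The left-hand side is an integer. Any prime power dividing $\binom{4m}{2m}$ is at most $4m$, which is less than $2^{2m}$. So $\ell=\pm1$.

Replacing $y$ by $-y$ and reversing the orientation of $N$ if necessary, we have $\ell=1$. Then $e^2=4A-u^2$ on $B$, so that $y_\pm$ restricts to $A\pm ue/2=(u\pm e)^2/4$. Since $y_+$ restricts to $f^\ast y$ and $R_0$ vanishes on $C$, this proves Proposition~\ref{KeyProposition}.\qed

\section{Holomorphic discs over geodesics}\label{DiscSection}

It remains to prove Proposition~\ref{DiscProposition}. In \S\ref{StandardSubsection} we choose an almost complex structure for which every prime geodesic bounds a holomorphic disc. In \S\ref{LengthSubsection} we show that these discs have the longest boundaries in their class, and in \S\ref{RegularitySubsection} we prove the infinitesimal version of this statement. In \S\ref{CountSubsection} we use these facts and the homology suspension to compute $y\ast y^m$.

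\subsection{The standard discs.}\label{StandardSubsection}

Identify $T^\ast M$ with $TM$, and $X\setminus(M\cup C)$ with $(0,1)\times SM$. The symplectic form is $d(r\alpha)$, where $r$ is the radial coordinate and $\alpha$ is the contact form of $SM$. Let $Z$ be the geodesic vector field and $\xi=\ker\alpha$. Taking horizontal and vertical components gives $\xi_v=v^\perp\oplus v^\perp$, with
\[d\alpha\big((Y,W),(Y_1,W_1)\big)=\langle W,Y_1\rangle-\langle W_1,Y\rangle.\]
The projection $\varpi\colon X\setminus M\to C$ identifies each fibre of $\xi$ along a geodesic $\gamma$ with the space $T_\gamma C$ of normal Jacobi fields. At $\gamma'(t)$ the Jacobi field $Y$ corresponds to $(Y(t),Y'(t))$.

Choose a compatible almost complex structure $J_0$ on $X$ that, on $(0,1)\times SM$, preserves $\xi$ and satisfies $J_0\partial_r=\varphi(r)Z$ with $\varphi>0$. Near $M$ we take the structure defined by the metric, for which
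\[\varphi=1,\qquad J_0(Y,W)=(rW,-Y/r).\]
Near $C$ we take the structure defined by the connection $\alpha$, the complex structure of the normal bundle, and a compatible almost complex structure on $C$. We can interpolate between these because the compatible complex structures on a fibre of $\xi$ form a contractible space.

For a unit speed geodesic $\gamma$ define
\[w_\gamma(s,t)=\rho(s)\gamma'(t),\qquad(s,t)\in[0,\infty)\times\R/\Z,\]
where $\rho(0)=0$ and $\varphi(\rho)\rho'=1$. Then $\partial_tw_\gamma=J_0\partial_sw_\gamma$. In the coordinate $\exp(-2\pi(s+\sqrt{-1}\,t))$ this map extends to an embedded holomorphic disc that meets $C$ once. It has class $\beta$ and area $1$, and we call it a \emph{standard disc}. The standard discs of $\gamma$ and of its reverse together form an embedded holomorphic sphere.

\begin{lemma}\label{MaslovLemma}
The normal bundle of a standard disc has Maslov index $n+2$. Consequently $\beta$ has Maslov index $n+4$.
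\end{lemma}

\begin{proof}
Over the interior, $d\varpi$ identifies the normal bundle with the trivial bundle with fibre $T_\gamma C$. The boundary condition is the horizontal Lagrangian, which is homotopic to the vertical one. In our trivialization the latter is the loop $V_t=\{Y\mid Y(t)=0\}$. Its crossings with $V_0$ are the conjugate instants in $(0,1]$, which have total multiplicity $3+(n-1)$.

The linearized geodesic flow turns a vertical vector $(0,W)$ towards $J_0(0,W)$. The space $V_t$ is the preimage of the vertical under this flow, so all crossings are positive as $t$ decreases, and decreasing $t$ is the boundary orientation. This proves the first claim. The tangent bundle of the disc contributes a further $2$.
\end{proof}

\subsection{The length of the boundary.}\label{LengthSubsection}

\begin{lemma}\label{LengthLemma}
The boundary of a $J_0$-holomorphic disc $w$ of class $\beta$ has length at most $1$. Equality holds only if $w$ is a standard disc, up to reparametrization.
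\end{lemma}

\begin{proof}
For small $\delta>0$ choose a smooth nondecreasing function $\chi$ with $\chi(r)=r/\delta$ for $r\leqslant\delta-\delta^2$ and $\chi(r)=1$ for $r\geqslant2\delta$. The form
\[d(\chi\alpha)=\chi'\,dr\wedge\alpha+\chi\,d\alpha\]
extends to a closed form on $X$. It vanishes on $M$, is nonnegative on complex lines, and has integral $1$ over a standard disc. Hence
\[\frac1\delta\int_{\{r\circ w\leqslant\delta-\delta^2\}}w^\ast d(r\alpha)+\int_{\{r\circ w\geqslant2\delta\}}w^\ast d\alpha\leqslant1.\]
Use the coordinates $(s,t)$ near the boundary, and let $v(t)$ be the speed of the boundary loop. The Cauchy--Riemann equation gives $r(w(s,t))=s\,v(t)+O(s^2)$, and the area density is $v(t)^2+O(s)$. Letting $\delta\to0$ and using Fatou's lemma, we obtain
\[\operatorname{length}(\partial w)+\int_{w^{-1}(X\setminus M)}w^\ast d\alpha\leqslant1.\]
If the length is $1$, then $\varpi\circ w$ is locally constant. Thus $w$ maps a nonempty open set into a standard disc. By unique continuation it maps the whole disc into the corresponding holomorphic sphere, with boundary in the equator. Since its area is $1$, it is a biholomorphism onto a hemisphere.
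\end{proof}

Let $o,o'$ be as in Lemma~\ref{PathLemma}. For a compatible $J$, let $\cM(J)$ be the moduli space of $J$-holomorphic discs of class $\beta$ with two boundary marked points that map to $o$ and $o'$. Its expected dimension is $3$. By the \emph{arc} of such a disc we mean the part of its boundary that runs from the first marked point to the second in the direction of increasing $t$.

Let $\gamma$ be the geodesic with $\gamma(0)=o$ and $\gamma(1-\varepsilon)=o'$, and regard $w_\gamma$ as a point of $\cM(J_0)$. The complementary arc of any disc has length at least $\varepsilon$. Lemmas~\ref{PathLemma} and \ref{LengthLemma} therefore have the following consequence.

\begin{corollary}\label{ArcCorollary}
The arc of every element of $\cM(J_0)$ other than $w_\gamma$ has length less than $1-\varepsilon$.
\end{corollary}

\subsection{Regularity.}\label{RegularitySubsection}

\begin{lemma}\label{RegularityLemma}
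The moduli space $\cM(J_0)$ is cut out transversely at $w_\gamma$, and the length of the arc has a nondegenerate maximum there.
\end{lemma}

\begin{proof}
Consider the linearized Cauchy--Riemann operator on sections that vanish at the marked points. It preserves the tangent bundle of the disc, on which it is surjective with kernel given by reparametrization. By Lemma~\ref{MaslovLemma} the induced operator on the normal bundle has index
\[(n-1)+(n+2)-2(n-1)=3.\]

Take an element of the kernel of the normal operator. Applying $d\varpi$ gives a function $\zeta(s,t)\in T_\gamma C$, defined for $s>0$ and smooth at the centre of the disc. Since $\varpi\circ w_\gamma$ is constant, the linearized equation is $\partial_t\zeta=J_0\partial_s\zeta$, where $J_0$ acts on $\xi$ at $w_\gamma(s,t)$. The function
\[\mathcal A(s)=\int_0^1d\alpha(\zeta,\partial_t\zeta)\,dt\]
tends to $0$ as $s\to\infty$, and
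\[\mathcal A'(s)=2\int_0^1d\alpha(\partial_s\zeta,J_0\partial_s\zeta)\,dt\geqslant0.\]

Write $\zeta=(Y,W)$ in $\xi_{\gamma'(t)}$. Then $\partial_t\zeta=(Y'-W,W'+KY)$, where primes denote covariant derivatives along $\gamma$ and $K$ is the curvature operator in the Jacobi equation. For small $s$ we have $r=s$, and the horizontal and vertical components of the original section are $Y$ and $sW$. These are smooth up to $s=0$, where the second vanishes, so $W$ is smooth up to $s=0$ as well. The first component of the linearized equation is $Y'-W=s\,\partial_sW$. Thus $W=Y'$ on the boundary, and there
\[\mathcal A(0)=\int_0^1\big(|Y'|^2-\langle KY,Y\rangle\big)\,dt.\]
This integral is therefore nonpositive. It vanishes only if $\zeta$ is constant, in which case $Y$ is a Jacobi field.

Now $Y$ vanishes at $t=0$ and $t=1-\varepsilon$. If it is a Jacobi field then it is zero, and so is the constant $\zeta$. The integral over the short interval $[1-\varepsilon,1]$ is nonnegative. So for a nonzero element of the kernel, the integral over $[0,1-\varepsilon]$ is negative.

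The kernel thus embeds as a negative definite subspace for the index form of $\gamma|_{[0,1-\varepsilon]}$. By Lemma~\ref{PathLemma} it has dimension at most $3$, so the operator is surjective. The last claim follows because the index form is the Hessian of the length.
\end{proof}

\subsection{Proof of Proposition~\ref{DiscProposition}.}\label{CountSubsection}

The area and Maslov index of $\beta$ were found in \S\ref{StandardSubsection}, so it remains to compute $y\ast y^m$.

The class $\beta$ has minimal positive area, and so a Gromov limit of discs in this class has just one nonconstant component. If the boundaries pass through the distinct points $o$ and $o'$, then this component is a disc, on which the marked points remain distinct. Thus $\cM(J)$ is compact, also as $J$ varies in a convergent sequence. For generic $J$ it is a closed $3$-manifold \cite{BiranCornea}, and its arcs define a class $[\cM]\in H_3(\Omega;\Z_2)$.

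In the pearl complex of \cite{BiranCornea}, represent $y^m$ by a minimum at one of $o,o'$ and the unit by a maximum at the other. A configuration contributing to the coefficient of $q$ in $y\ast y^m$ contains exactly one nonconstant disc. This must be the disc at which the three legs meet, since a disc with only two boundary constraints moves in a family of dimension at least $3$. The coefficient is therefore the number of discs in $\cM(J)$, together with a point on one specified arc, such that this point lies on a cycle dual to $y$. Exchanging the roles of $o$ and $o'$ exchanges the two arcs, so we may assume that the specified arc is the one defined in \S\ref{LengthSubsection}. In other words, the coefficient is the value of $y$ on the homology suspension of $[\cM]$. By Lemma~\ref{PathLemma} it suffices to prove that $[\cM]\neq0$.

Replace each arc by the broken geodesic through a fixed large number of points that divide it into pieces of equal length. This does not change $[\cM]$, and the energy of the broken geodesic is at most the square of the length of the arc. Near $w_\gamma$ the replacement is smooth, and at $w_\gamma$ it gives the geodesic of length $1-\varepsilon$.

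By Lemma~\ref{RegularityLemma} there is a closed $3$-ball $\mathcal B\subset\cM(J_0)$ about $w_\gamma$ on which the energy has a unique maximum, at $w_\gamma$, and this maximum is nondegenerate. The geodesic has index $3$, so by the Morse lemma $(\mathcal B,\partial\mathcal B)$ represents the generator of
\[H_3(\Omega^{<1},\Omega^{<1-\varepsilon};\Z_2)\cong\Z_2.\]
Now let $J$ be generic and close to $J_0$. By the implicit function theorem, $\cM(J)$ contains a ball close to $\mathcal B$. By compactness and Corollary~\ref{ArcCorollary}, the rest of $\cM(J)$ maps into $\Omega^{<1-\varepsilon}$. Hence $\cM(J)$ maps into $\Omega^{<1}$ and represents the same generator, so its class in $H_3(\Omega^{<1};\Z_2)$ is nonzero. By Lemma~\ref{PathLemma} we have $[\cM]\neq0$. This proves Proposition~\ref{DiscProposition}, and with it Proposition~\ref{KeyProposition} and Theorem~\ref{MainTheorem}.\qed

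\end{document}
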